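\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\pa}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\g}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}

\begin{document}

\title{Abnormal curves and analytic hypoellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We first show that, along a suitable abnormal arc and after rescaling, an analytic sub-Laplacian of rank 2 is a small perturbation of a metabelian model. From this we obtain non-analytic solutions for every such operator that admits a nonconstant abnormal curve. This proves the rank-2 case of a conjecture made by Treves in 1978, in every dimension. In particular, in dimension at least 4 no sub-Laplacian of rank 2 is analytic hypoelliptic.
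\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Deciding which sums of squares of analytic vector fields have only analytic solutions is a long-standing problem in the theory of subelliptic equations. Let $(M,\D,g)$ be an analytic sub-Riemannian manifold. By a \emph{sub-Laplacian} we mean an operator that reads, in analytic local orthonormal frames $X_1,\dots,X_r$ of $\D$,
\begin{equation}\label{eq:L}
L=\sum_{j=1}^rX_j^2+\sum_{j=1}^rb_jX_j+b_0,
\end{equation}
with real-valued analytic coefficients $b_j$. By H\"ormander's theorem \cite{Hor67}, a distribution $u$ is smooth wherever $Lu$ is. The operator is \emph{analytic hypoelliptic} in an open set $\Omega$ if $u$ is analytic on every open subset of $\Omega$ on which $Lu$ is analytic. The remaining definitions are collected in Section~2.

Baouendi and Goulaouic \cite{BG72} discovered that this property can fail. Treves \cite{Tre78} and Tartakoff \cite{Tar80} proved that it holds when the characteristic manifold $\D^\perp\setminus0\subset T^*M$ is symplectic, for instance when $\D$ is a contact distribution. In \cite{Tre78}, Treves also conjectured that analytic hypoellipticity fails whenever the characteristic manifold contains a curve that is symplectically orthogonal to it. Such curves are the lifts of the \emph{abnormal curves} of $\D$, see \cite{Hsu92}. For sub-Laplacians the conjecture therefore takes the following form.
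\begin{itemize}
\item[(T)] \emph{If $\Omega$ contains a nonconstant abnormal curve, then $L$ is not analytic hypoelliptic in $\Omega$.}
\end{itemize}
Treves later proposed a necessary and sufficient condition \cite{Tre99}, whose sufficiency was disproved by Albano, Bove and Mughetti \cite{ABM18}. Their examples do not bear on (T). To our knowledge, (T) has remained open even for two independent vector fields in $\R^3$. Surveys of the subject are \cite{Chr96,BM20}.

M\'etivier \cite{Met80} extended the example of \cite{BG72} to a large class of operators with double characteristics. In rank 2 the situation is more degenerate, because abnormal covectors annihilate all brackets of length two. The basic example is
\begin{equation}\label{eq:model}
\pa_x^2+(\pa_y+x^m\pa_z)^2,\qquad m\geq2.
\end{equation}
Separation of variables leads to a non-selfadjoint eigenvalue problem. Through it, the operator \eqref{eq:model} was shown not to be analytic hypoelliptic by Helffer \cite{Hel82}, Pham The Lai and Robert \cite{PR80}, and Hanges and Himonas \cite{HH91} for some values of $m$, and by Christ \cite{Chr92} for all $m$. Further families are treated in \cite{Chr93,Hos95,CC03}. The results in rank 2 that we know of all require a symmetry or a special form of the coefficients. They do not cover, for example, a general analytic metric on the Martinet distribution.

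In this paper we prove (T) for all distributions of rank 2.

\begin{theorem}\label{thm:main}
Let $L$ be a sub-Laplacian on an analytic sub-Riemannian manifold of rank $2$ and dimension $n\geq3$. If an open set $\Omega$ contains a nonconstant abnormal curve, then $L$ is not analytic hypoelliptic in $\Omega$. More precisely, there are an open set $U\subset\Omega$, a point $p\in U$, and $u\in C^\infty(U)$ with $Lu=0$, such that $u$ is not of Gevrey class $G^s$ near $p$ for any $s<3$.
\end{theorem}

The curve may be isolated, it need not be smooth or length-minimizing, and $\D$ need not be equiregular. For $n\geq4$ the hypothesis always holds, and we obtain the following.

\begin{corollary}\label{cor:main}
If $n\geq4$, a sub-Laplacian of rank $2$ is not analytic hypoelliptic in any nonempty open set. An equiregular sub-Laplacian of rank $2$ in dimension $n\geq3$ is analytic hypoelliptic if and only if $n=3$.
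\end{corollary}

Our starting point is an idea of Le Donne, Paddeu and Socionovo \cite{LPS24}. They observed that, for a metabelian distribution written in exponential coordinates of the second type, the flow of a control acts trivially on the vertical directions. Abnormal covectors are then constant, and in rank 2 the Goh condition becomes one analytic equation in the plane. They use this equation to prove that geodesics are $C^1$; see also \cite{LLNPR26} for the Sard property in metabelian groups.

In Section~3 we note that, along a single analytic abnormal arc, the same mechanism works for every distribution of rank 2. The constant covector provides a direction in which solutions can oscillate. The multiplicity of the planar equation selects the exponent $m$ of the metabelian model \eqref{eq:model}, and a rescaling makes $L$ a small perturbation of that model.

Section~4 contains the proof of Theorem~\ref{thm:main}, by way of the more precise Theorem~\ref{thm:strong}. Variables cannot be separated, so we build approximate solutions with exponentially small error. We do this with one Neumann series in a space of power series, on which the model has a right inverse of Toeplitz type. Neither the simplicity nor the location of the eigenvalue of the model is needed. Three ingredients of that section are classical: cutting expansions at an order proportional to the large parameter (see \cite{Sjo82}), turning a regularity property into an a priori estimate (see \cite{Ole73}), and using $L^2$ solvability to pass from approximate to exact solutions (see \cite{Met80}).

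In Section~5 we show that in dimension 3 the Gevrey exponent given by Theorem~\ref{thm:strong} is optimal. We do not prove (T) in rank $r\geq3$, and we make no claim about its converse.

\section{Preliminary notions}

From now on $M$ is an analytic manifold of dimension $n\geq3$, the distribution $\D\subset TM$ is analytic, bracket-generating and of rank 2, and $g$ is an analytic metric on $\D$. We denote by $\D^k_p$ the span at $p$ of the brackets of length at most $k$ of sections of $\D$. The \emph{step} at $p$ is the least $k$ with $\D^k_p=T_pM$. The distribution is \emph{equiregular} if each $\D^k$ has constant rank. All our arguments are local, so we fix an analytic orthonormal frame $X_1,X_2$ and put $X_{12}:=[X_1,X_2]$.

\subsection{Abnormal curves}
For a vector field $Z$, let $H_Z(\la):=\la(Z)$ be the associated function on $T^*M$, and let $\vec H_Z$ be its Hamiltonian field, so that $\vec H_ZH_{Z'}=H_{[Z,Z']}$. We abbreviate by $H_1,H_2,H_{12}$ the functions associated to $X_1,X_2,X_{12}$. Horizontal curves are parametrized by arc length.

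\begin{definition}
A horizontal curve $\g$, with $\dot\g=u_1X_1+u_2X_2$, is \emph{abnormal} if it has an absolutely continuous lift $\la$ to $\D^\perp\setminus0$ with
\begin{equation}\label{eq:lift}
\dot\la=u_1\vec H_1(\la)+u_2\vec H_2(\la).
\end{equation}
We call $\la$ an \emph{abnormal lift} of $\g$.
\end{definition}

Equation \eqref{eq:lift} says that $\la$ is transported by the flow of the control, see \cite{ABB20}. The definition does not depend on the frame, since $\vec H_{aZ}=a\vec H_Z$ on $\D^\perp$ for every function $a$ and every section $Z$ of $\D$. Along any solution of \eqref{eq:lift} we have
\begin{equation}\label{eq:H}
\dot H_1=-u_2H_{12},\qquad \dot H_2=u_1H_{12}.
\end{equation}
Hence abnormal lifts of nonconstant curves satisfy the \emph{Goh condition} $H_{12}(\la)=0$.

For $n=3$, the \emph{Martinet set} $\Sigma:=\{p\mid \D^2_p=\D_p\}$ is an analytic set with empty interior. A nonconstant horizontal curve is abnormal if and only if it lies in $\Sigma$. One implication is the Goh condition. For the other, over $\Sigma$ the function $H_{12}$ is a combination of $H_1$ and $H_2$, so \eqref{eq:H} is a homogeneous linear system and preserves $H_1=H_2=0$.

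The next lemma is standard. The curves in its second part are the regular abnormal curves of \cite{LS95}.

\begin{lemma}\label{lem:arc}
Let $\Omega\subset M$ be open and nonempty.
\begin{itemize}
\item[i)] If $n=3$ and $\Omega$ contains a nonconstant abnormal curve, then it contains an embedded analytic abnormal arc.
\item[ii)] If $n\geq4$, then $\Omega$ contains an embedded analytic abnormal arc with a lift that nowhere annihilates $\D^3$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $\g$ be the given curve. The set $\Sigma\cap\Omega$ is a locally finite union of connected analytic submanifolds of dimension at most 2, see \cite{BM88}. For one of them, say $S$, the set $\g^{-1}(S)$ has positive measure. At almost every time in this set, $\dot\g$ is a nonzero vector of $TS\cap\D$. In particular $\dim S\geq1$.

If $\dim S=1$, the points of $S$ at which $TS\subset\D$ form an analytic subset of $S$ with an accumulation point. Thus $S$ is horizontal. If $\dim S=2$, then $S$ is not an integral surface of $\D$, because $\D$ is bracket-generating. So $TS\cap\D$ is an analytic line field on some open part of $S$, and we take one of its integral curves. In both cases we get an analytic horizontal arc in $\Sigma\cap\Omega$.

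ii) Shrink $\Omega$ so that $X_1,X_2,X_{12}$ are independent. Then $W:=\{H_1=H_2=H_{12}=0\}$ is an analytic submanifold of $T^*\Omega$. Put $H_{i12}:=H_{[X_i,X_{12}]}$. There is $\la_0\in W$ at which $(H_{112},H_{212})\neq0$, since otherwise $\D^2$ would be involutive of rank $3<n$. The analytic field $H_{212}\vec H_1-H_{112}\vec H_2$ is tangent to $W$, and its projection to $M$ is nonzero at $\la_0$. A short piece of its integral curve through $\la_0$ is, after reparametrization, the required lift.
\end{proof}

\subsection{Gevrey classes and solvability}
A smooth function $u$ is of class $G^s$ near $p$, for $s\geq1$, if $|\pa^\alpha u|\leq C^{|\alpha|+1}(\alpha!)^s$ on some neighborhood of $p$, for some $C$ and all $\alpha$. The class $G^1$ consists of the analytic functions, and for $s>1$ the class $G^s$ contains cutoff functions.

\begin{lemma}\label{lem:solve}
Let $L$ be as in \eqref{eq:L}, in coordinates in which one of the fields of the frame is $\pa_x$. Let $U=(-\de,\de)^n$ with $\de$ small. Then for every $f\in L^2(U)$ there is $r\in L^2(U)$ with $Lr=f$ and $\|r\|\leq\|f\|$.
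\end{lemma}

\begin{proof}
The formal adjoint $L^*$ is again of the form \eqref{eq:L}. For $\varphi\in C_c^\infty(U)$, integration by parts gives
\[
-\operatorname{Re}\langle L^*\varphi,\varphi\rangle\geq\tfrac12\|X_1\varphi\|^2+\tfrac12\|X_2\varphi\|^2-C\|\varphi\|^2.
\]
Since $\|\varphi\|\leq2\de\|\pa_x\varphi\|$, we get $\|\varphi\|\leq\|L^*\varphi\|$ for small $\de$. The Hahn--Banach theorem concludes the proof.
\end{proof}

\subsection{A nonlinear eigenvalue problem}
For an integer $m\geq2$ and $\eta\in\C$, define
\[
P(\eta):=-\pa_\xi^2+(\eta+\xi^m)^2,\qquad \xi\in\R.
\]
Let $\B$ be the Banach space of functions on $\R$ with finite norm
\[
\|f\|_\B:=\sum_{j+ml\leq2m}\|\xi^j\pa_\xi^lf\|_{L^2(\R)}.
\]
It is well known that the anharmonic oscillator $P(0):\B\to L^2(\R)$ is an isomorphism. The operator $P(\eta)-P(0)=2\eta\xi^m+\eta^2$ is compact from $\B$ to $L^2(\R)$. By the analytic Fredholm theorem, $P(\eta)$ is invertible outside a discrete subset of $\C$. The following result says that this subset is not empty.

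\begin{theorem}[Christ \cite{Chr92}; see also \cite{PR80,HH91}]\label{thm:christ}
For every integer $m\geq2$ there are $\zeta\in\C$ and a bounded function $f\not\equiv0$ on $\R$ with $P(\zeta)f=0$.
\end{theorem}

For large $|\xi|$ such a function satisfies $(|f|^2)''\geq|f|^2$. Being bounded, it decays exponentially, and by the equation so do $f''$ and $f'$. Hence $f\in\B$. For each $m$ we fix such a pair $(\zeta,f)$ with $\|f\|_{L^2}=1$. We also fix $\rho\in(0,1]$ such that
\begin{equation}\label{eq:circle}
P(\eta):\B\to L^2(\R)\ \text{ is invertible whenever }|\eta-\zeta|=\rho.
\end{equation}

\section{The metabelian model along an abnormal arc}

\subsection{Adapted exponential coordinates}
The proof of the following normal form adapts the argument of \cite[Sections 3 and 4]{LPS24}. In the metabelian case the flow acts trivially on the vertical directions everywhere. In general we can arrange this on a hypersurface containing the arc, which is enough.

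\begin{proposition}\label{prop:normal}
Let $\g$ be an arc given by Lemma~\ref{lem:arc}. There are an integer $m\geq2$, analytic coordinates $(x,y,z)\in\R\times\R\times\R^{n-2}$ centered at a point $p$ of $\g$, and an analytic orthonormal frame $X,Y$ of $\D$ near $p$, such that $X=\pa_x$ and
\begin{equation}\label{eq:normal}
\begin{split}
Y={}&(1+xa)\pa_y+xa'\pa_x+\Big(x^m\psi(x,y)+x\sum_{k\geq1}z_ka_k\Big)\pa_{z_1}\\
&+x\sum_{k\geq2}a_k'\pa_{z_k}.
\end{split}
\end{equation}
Here $a,a',a_k,a'_k,\psi$ are analytic and $\psi(0,0)=1$. If $n\geq4$, then $m=2$.
\end{proposition}

\begin{proof}
Write $\dot\g=\cos\vartheta\,X_1+\sin\vartheta\,X_2$, and extend $\vartheta$ analytically to a neighborhood of an interior point $\g(0)$. Rotating the frame by $\vartheta$, we obtain an orthonormal frame $X,Y$ such that $\g$ is an integral curve of $Y$. Let $z\mapsto\sigma(z)$ parametrize an analytic submanifold of dimension $n-2$ transversal to $\D$, with $\sigma(0)=\g(0)$. Denoting flows by $\Phi$, we use the coordinates
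\[
(x,y,z)\longmapsto\Phi^x_X\circ\Phi^y_Y(\sigma(z)).
\]
Then $X=\pa_x$ everywhere, $Y=\pa_y$ on $\{x=0\}$, and $\g(y)=(0,y,0)$.

The flow of $Y$ preserves $\{x=0\}$ and acts on it by translations in $y$. Therefore
\[
(\Phi^y_Y)_*\pa_{z_k}=\pa_{z_k}\quad\text{on }\{x=0\},\qquad k=1,\dots,n-2.
\]
The abnormal lift $\la$ is transported by this flow and annihilates $\pa_x$ and $\pa_y$. So it has constant coefficients, and after a linear change of the variables $z$ we have $\la=dz_1$ along $\g$.

Consider the analytic function of two variables $F(x,y):=(Yz_1)(x,y,0)$. It vanishes for $x=0$, and along $\g$
\[
\la([X,Y])=\pa_xF(0,y),\qquad \la([X,[X,Y]])=\pa_x^2F(0,y).
\]
The Goh condition says that the line $\{x=0\}$ lies in the plane analytic variety $\{\pa_xF=0\}$. Thus $x^2$ divides $F$.

Suppose $n\geq4$. Differentiating the Goh condition along $\g$ gives $\la([Y,[X,Y]])=0$. Since $\la$ does not annihilate $\D^3$, we get $\pa_x^2F(0,0)\neq0$. Hence $F=x^2\psi$ with $\psi(0,0)\neq0$.

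Suppose $n=3$. Then $F\not\equiv0$, since otherwise $\{z=0\}$ would be an integral surface. So $F=x^m\psi$ for some $m\geq2$, with $\psi(0,\cdot)\not\equiv0$. After a small translation in $y$ we have $\psi(0,0)\neq0$.

In both cases we multiply $z_1$ by a constant to get $\psi(0,0)=1$. The field $Y-\pa_y$ vanishes on $\{x=0\}$, and the function $Yz_1-F$ vanishes both on $\{x=0\}$ and on $\{z=0\}$. This gives \eqref{eq:normal}.
\end{proof}

A rotation of the frame changes $X_1^2+X_2^2$ only by a horizontal vector field. So, with new coefficients $b_j$,
\begin{equation}\label{eq:LXY}
L=X^2+Y^2+b_1X+b_2Y+b_0.
\end{equation}
The \emph{metabelian model} of $L$ at $p$ is the operator \eqref{eq:model}, associated to the fields $\pa_x$ and $\pa_y+x^m\pa_{z_1}$.

\subsection{Rescaling}
For a small parameter $h>0$ we introduce variables $\xi\in\R$ and $t\in\R^{n-2}$ by
\begin{equation}\label{eq:scale}
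x=h\xi,\qquad z_1=h^mt_1,\qquad z_k=ht_k\quad(k\geq2).
\end{equation}
The variable $y$ is not rescaled. We write $w=(w_0,\dots,w_{n-2}):=(y,t)$, and we set
\begin{equation}\label{eq:E}
E:=\exp\Big(\frac1h\Big(i\zeta y+it_1-\frac12\sum_kt_k^2\Big)\Big).
\end{equation}
This function oscillates with frequency $h^{-m-1}$ in the direction of the abnormal covector $dz_1$.

\begin{definition}
A \emph{coefficient} is a polynomial in $(h,t)$ whose coefficients are analytic functions of $(x,y,z)$ near the origin. We substitute for $z$ by \eqref{eq:scale} but keep $x$ as an argument, so that a coefficient is an analytic function $q(x,w,h)$ near the origin. A \emph{term of order} $\nu$ is an operator
\[
q\,\xi^j\pa_\xi^l(h\pa_w)^\beta,\qquad j+ml\leq\nu m,
\]
where $q$ is a coefficient and $x=h\xi$. The term is \emph{negligible} if $q(0,0,0)=0$, or if $(h\pa_w)^\beta$ contains a derivative in some $t_k$.
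\end{definition}

\begin{lemma}\label{lem:rescale}
Let $L$ be given by \eqref{eq:normal} and \eqref{eq:LXY}, with $m=2$ if $n\geq4$. Then
\begin{equation}\label{eq:conj}
-h^2E^{-1}LE=P(\zeta-ih\pa_y)+Q,
\end{equation}
where $Q$ is a finite sum of negligible terms of order $2$.
\end{lemma}

\begin{proof}
We have $hX=\pa_\xi$. The variables $t_k$ with $k\geq2$ occur only when $m=2$, so
\[
\begin{split}
hY={}&(1+xa)h\pa_y+xa'\pa_\xi+\Big(\xi^m\psi+\xi ht_1a_1+\xi\sum_{k\geq2}t_ka_k\Big)h\pa_{t_1}\\
&+\xi\sum_{k\geq2}a'_k\,h\pa_{t_k}.
\end{split}
\]
Conjugation by $E$ fixes $\pa_\xi$, and replaces
\[
h\pa_y\ \text{ by }\ h\pa_y+i\zeta,\qquad h\pa_{t_1}\ \text{ by }\ h\pa_{t_1}+i-t_1,
\]
and $h\pa_{t_k}$ by $h\pa_{t_k}-t_k$ for $k\geq2$. Since $\psi(0,0)=1$, we obtain
\[
E^{-1}(hY)E=Y_0+Y_1,\qquad Y_0:=i(\zeta+\xi^m)+h\pa_y,
\]
where $Y_1$ is a finite sum of negligible terms of order 1.

The commutator of $\pa_\xi$ or of $h\pa_{w_j}$ with a coefficient is $h$ times a coefficient, and $[\pa_\xi,\xi^j]=j\xi^{j-1}$. Therefore the product of two terms of order 1 is a sum of terms of order 2, and these are all negligible if one of the two factors is. This applies to $Y_0Y_1+Y_1Y_0+Y_1^2$. The operator
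\[
h^2(b_1X+b_2Y+b_0)=hb_1(hX)+hb_2(hY)+h^2b_0
\]
contributes only terms whose coefficient contains a factor $h$. Finally, $-\pa_\xi^2-Y_0^2=P(\zeta-ih\pa_y)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}: non-analytic solutions}

In this section $L$ is as in Lemma~\ref{lem:rescale}, and $U:=(-\de,\de)^n$. We prove the following statement, which keeps track of the exponent $m$.

\begin{theorem}\label{thm:strong}
For every sufficiently small $\de$ there is $u\in C^\infty(U)$ with $Lu=0$ that is not of class $G^s$ near the origin for any $s<m+1$.
\end{theorem}

\subsection{Approximate solutions}
Let $\widetilde U\supset U$ be the set in which $z_1$ ranges over $\R$ and the other coordinates over $(-\de,\de)$. Let $\Lambda_h$ be the orthogonal projection of $L^2(\widetilde U)$ onto the functions whose Fourier transform in $z_1$ is supported in $\{|\tau|\leq\frac12h^{-m-1}\}$.

\begin{proposition}\label{prop:quasi}
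There is $\e>0$ such that, for every sufficiently small $\de$, there are functions $u_h\in L^2(\widetilde U)\cap H^2(U)$ for which the following hold as $h\to0$.
\begin{itemize}
\item[i)] $\|u_h\|_{L^2(U)}\leq e^{1/h}$ and $\|Lu_h\|_{L^2(U)}\leq e^{-\e^2/h}$.
\item[ii)] There is $N$ such that $\|u_h\|_{L^2(V)}\geq h^N$ for each fixed neighborhood $V\subset U$ of the origin.
\item[iii)] $\|u_h\|_{L^2(\widetilde U\cap\{|z_1|>b\})}\leq e^{-\e^2/h}$ for each fixed $b>0$.
\item[iv)] $\|\Lambda_hu_h\|_{L^2(\widetilde U)}\leq e^{-\e^2/h}$.
\end{itemize}
\end{proposition}

\begin{proof}
We look for $u_h$ in the form $Ev$, with $v$ a power series in $w$. Let $0<h\leq\e<1$, with $\e$ to be fixed in Step~3. Recall $\rho$ from \eqref{eq:circle}, and put
\[
\begin{gathered}
\rho_0:=\rho,\qquad \rho_k:=\e\quad(k\geq1),\\
\kappa:=4ne^n\e^2,\qquad K:=\lfloor\kappa/h\rfloor,\qquad R_j:=\kappa/\rho_j.
\end{gathered}
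\]
Note that $R_j\leq C\e$ for all $j$. Constants $C$ never depend on $h$, and until $\e$ is fixed they do not depend on $\e$ either.

\smallskip
\emph{Step 1: a space of power series.} For $\alpha\in\N^{n-1}$ let
\[
e_\alpha(w):=\prod_j\frac{(\rho_jw_j/h)^{\alpha_j}}{\alpha_j!}.
\]
If $B$ is $\B$ or $L^2(\R)$, let $\ell(B)$ be the Banach space of series $v=\sum_\alpha v_\alpha e_\alpha$, with $v_\alpha\in B$ and $\|v\|:=\sum_\alpha\|v_\alpha\|_B<\infty$. Such a series is an entire $B$-valued function of $w$, and
\begin{equation}\label{eq:growth}
\|v(w)\|_B\leq\|v\|\exp\Big(\frac1h\sum_j\rho_j|w_j|\Big).
\end{equation}
Denoting by $1_j$ the $j$-th unit multi-index, we have
\begin{equation}\label{eq:shifts}
(h\pa_{w_j}v)_\alpha=\rho_jv_{\alpha+1_j},\qquad w_je_\alpha=\frac{h(\alpha_j+1)}{\rho_j}\,e_{\alpha+1_j}.
\end{equation}
Let $\Pi$ be the truncation of a power series to total degree at most $K$. By \eqref{eq:shifts}, the operator $h\pa_{w_j}$ has norm at most $\rho_j$, and $v\mapsto\Pi(w_jv)$ has norm at most $R_j$. Since $\Pi(w_j\Pi v)=\Pi(w_jv)$, iteration gives
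\begin{equation}\label{eq:mult}
\|\Pi(w^\beta v)\|\leq R^\beta\|v\|,\qquad \beta\in\N^{n-1}.
\end{equation}

\smallskip
\emph{Step 2: a right inverse for the model.} Set
\[
\mathcal P:=P(\zeta-ih\pa_y):\ell(\B)\to\ell(L^2).
\]
Write $P(\zeta-i\rho\mu)=P_0+P_1\mu+P_2\mu^2$ for $\mu\in\C$. By \eqref{eq:shifts},
\[
(\mathcal Pv)_\alpha=\sum_{i=0}^2P_iv_{\alpha+i1_0}.
\]
By \eqref{eq:circle}, the inverse $P(\zeta-i\rho\mu)^{-1}$ is holomorphic near the circle $|\mu|=1$. Its Laurent expansion $\sum_{k\in\Z}T_k\mu^k$ therefore satisfies $\sum_k\|T_k\|_{L^2\to\B}<\infty$. Moreover, $\sum_iP_iT_{k-i}$ is the identity for $k=0$ and is zero otherwise.

For $\varphi\in\ell(L^2)$ put $\varphi_\alpha:=0$ when $\alpha_0<0$, and define
\[
(T\varphi)_\alpha:=\sum_{k\in\Z}T_k\varphi_{\alpha+k1_0},\qquad\alpha\in\N^{n-1}.
\]
The formula for $(\mathcal Pv)_\alpha$ only involves indices in $\N^{n-1}$, so $\mathcal PT\varphi=\varphi$. The norm of $T:\ell(L^2)\to\ell(\B)$ is at most $\sum_k\|T_k\|$, which is independent of $h$ and $\e$.

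\smallskip
\emph{Step 3: the perturbed equation.} In each coefficient $q(x,w,h)$ of $Q$, replace $x=h\xi$ by $\max\{-\e,\min\{h\xi,\e\}\}$. Leave the factors $\xi^j\pa_\xi^l$ unchanged. The resulting operator $\widetilde Q$ is defined for all $\xi\in\R$, and it agrees with $Q$ where $|x|<\e$. We claim that, for small $\e$,
\begin{equation}\label{eq:small}
\|\Pi\widetilde Q\|_{\ell(\B)\to\ell(L^2)}\leq C\e.
\end{equation}

Consider one term of $\widetilde Q$. The operator $\xi^j\pa_\xi^l$ has norm at most 1 from $\ell(\B)$ to $\ell(L^2)$. The operator $(h\pa_w)^\beta$ has norm at most 1, and at most $\e$ if it contains a derivative in some $t_k$. Next, expand $q=\sum_\beta q_\beta(x,h)w^\beta$. By Cauchy's estimates, $|q_\beta|\leq Cr_0^{-|\beta|}$ for $|x|,h\leq r_0$, with a fixed $r_0>0$. By \eqref{eq:mult}, the operator $\varphi\mapsto\Pi(q\varphi)$ on $\ell(L^2)$ has norm at most
\[
\sum_\beta R^\beta\sup_{|x|\leq\e}|q_\beta(x,h)|\leq|q(0,0,0)|+C\e.
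\]
All the terms are negligible, so \eqref{eq:small} follows.

Regard the eigenfunction $f$ as the element $fe_0$ of $\ell(\B)$. Then $\mathcal Pf=P(\zeta)f=0$. For small $\e$ the Neumann series defines
\[
v:=(1+T\Pi\widetilde Q)^{-1}f\in\ell(\B),
\]
and we have
\begin{equation}\label{eq:v}
\mathcal Pv+\Pi\widetilde Qv=0,\qquad \|v-f\|\leq\tfrac14.
\end{equation}
We now fix $\e$ so small that \eqref{eq:v} holds, that the coefficients of $\widetilde Q$ are holomorphic near the polydisc $\{|w_j|\leq R_j\}$, and that $n\e^2+\e\leq1/40$. We take $\de\leq\e^2/(1+|\zeta|)$, small enough for the analytic functions in \eqref{eq:normal} and \eqref{eq:LXY} to be defined near $\overline U$. Finally, we set $u_h:=Ev$.

\smallskip
\emph{Step 4: size of $u_h$.} Write $|t|_1:=\sum_k|t_k|$. For $|y|<\de$, for real $t$, and for every $\beta$, estimate \eqref{eq:growth} gives
\begin{equation}\label{eq:size}
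\|E\,(h\pa_w)^\beta v(w)\|_\B\leq C\exp\Big(\frac1h\Big(\e^2+\e|t|_1-\frac{|t|^2}2\Big)\Big).
\end{equation}
The exponent is at most $n\e^2/h$, which proves the first bound in i). In addition,
\begin{equation}\label{eq:far}
\e|t|_1-\frac{|t|^2}2\leq-\frac{|t|^2}4\qquad\text{if }|t|\geq4n\e.
\end{equation}
Since $|z_1|>b$ means $|t_1|>bh^{-m}$, property iii) follows.

If $|w_j|\leq h$ for all $j$, then $|e_\alpha(w)|\leq1$ for all $\alpha$, and $|E|\geq1/C$. By \eqref{eq:v} we have $\|v(w)-f\|_{L^2}\leq1/4$ for such $w$. Choose $\xi_0$ with $\|f\|_{L^2(-\xi_0,\xi_0)}\geq1/2$. The set $\{|\xi|\leq\xi_0,\ |w_j|\leq h\}$ shrinks to the origin in the coordinates $(x,y,z)$, and the Jacobian of \eqref{eq:scale} is a power of $h$. Integrating $|u_h|^2$ over this set proves ii).

\smallskip
\emph{Step 5: size of $Lu_h$.} We estimate $Lu_h$ in $L^2(\{|\xi|<\de/h\})$ for each fixed $w$, distinguishing two regions.

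Suppose first that $|t|\leq4n\e$. Then $|w_j|\leq e^{-n}R_j$ for all $j$, because $e^{-n}R_0\geq4n\e^2>\de$ and $e^{-n}R_k=4n\e$ for $k\geq1$. By \eqref{eq:conj} and \eqref{eq:v},
\[
-h^2Lu_h=E\,(\varphi-\Pi\varphi),\qquad \varphi:=\widetilde Qv.
\]
The $L^2(\R)$-valued function $\varphi$ is holomorphic near the polydisc $\{|w_j|\leq R_j\}$. By \eqref{eq:growth}, its norm there is at most $Ce^{(n-1)\kappa/h}$. Apply Cauchy's estimates to $\mu\mapsto\varphi(\mu w)$ on the disc $|\mu|\leq e^n$. Since $K+1>\kappa/h$, we get
\[
\|(\varphi-\Pi\varphi)(w)\|_{L^2}\leq Ce^{(n-1)\kappa/h}\sum_{k>K}e^{-nk}\leq Ce^{-\kappa/h}.
\]
As $|E|\leq e^{\e^2/h}$ and $\kappa\geq3\e^2$, the norm of $h^2Lu_h$ is at most $Ce^{-2\e^2/h}$.

Suppose now that $|t|>4n\e$. On $U$ we have $|t|\leq Ch^{-m}$, so the coefficients in \eqref{eq:conj} are bounded by $Ch^{-C}$. By \eqref{eq:size} and \eqref{eq:far}, the norm of $h^2Lu_h$ is at most
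\[
Ch^{-C}e^{(\e^2-4n^2\e^2)/h}\leq Ch^{-C}e^{-2\e^2/h}.
\]
Integration in $(y,z)$ gives the second bound in i).

\smallskip
\emph{Step 6: low frequencies.} Let $|\tau|\leq\frac12h^{-m-1}$ and $\omega:=\tau h^{m+1}$. The Fourier transform of $u_h$ in $z_1$ is
\[
\widehat u_h(\tau)=h^m\int_\R e^{-i\omega t_1/h}Ev\,dt_1.
\]
The integrand is entire in $t_1$, with Gaussian decay in horizontal strips, so we may integrate over $\R+i/2$. For $t_1=\theta+i/2$,
\[
\operatorname{Re}\Big(i(1-\omega)t_1-\frac{t_1^2}2\Big)=-\frac{1-\omega}2+\frac18-\frac{\theta^2}2\leq-\frac18-\frac{\theta^2}2.
\]
Together with \eqref{eq:growth}, this gives, uniformly in $|y|<\de$ and in $z_k$ for $k\geq2$,
\[
\|\widehat u_h(\tau)\|_{L^2(d\xi)}\leq C\exp\Big(\frac1h\Big(-\frac18+\e+n\e^2\Big)\Big)\leq Ce^{-1/(10h)}.
\]
The interval of frequencies has length $h^{-m-1}$, and $\e^2<1/10$. Plancherel's theorem now yields iv).
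\end{proof}

\subsection{Exact solutions}

\begin{proof}[Proof of Theorem~\ref{thm:strong}]
Take $\de$ small enough for Lemma~\ref{lem:solve} and Proposition~\ref{prop:quasi}. The space
\[
\mathcal N:=\{u\in L^2(U)\mid Lu=0\}
\]
is closed in $L^2(U)$, and it consists of smooth functions by \cite{Hor67}. For integers $j>1/\de$, let $V_j:=(-1/j,1/j)^n$, $s_j:=m+1-1/j$, and
\[
\mathcal N_j:=\big\{u\in\mathcal N\ \big|\ \|\pa_{z_1}^ku\|_{L^2(V_j)}\leq j^{k+1}(k!)^{s_j}\text{ for all }k\in\N\big\}.
\]
These sets are closed, convex and symmetric. If the theorem were false, they would cover $\mathcal N$. By Baire's theorem, one of them would contain a ball centered at $0$. So there would be a cube $V\subset U$ centered at the origin, and $s\in(1,m+1)$, such that
\begin{equation}\label{eq:apriori}
\|\pa_{z_1}^ku\|_{L^2(V)}\leq C^{k+1}(k!)^s\|u\|_{L^2(U)},\qquad u\in\mathcal N,\ k\in\N.
\end{equation}
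We show that this is impossible.

By Lemma~\ref{lem:solve} and Proposition~\ref{prop:quasi}.i), we can write
\[
u_h=\tilde u_h+r_h,\qquad \tilde u_h\in\mathcal N,\qquad \|r_h\|_{L^2(U)}\leq e^{-\e^2/h},
\]
and then $\|\tilde u_h\|_{L^2(U)}\leq2e^{1/h}$. Choose a cutoff $\chi=\chi_0\chi_1$ supported in $V$, where $\chi_0$ does not depend on $z_1$, and $\chi_1\in G^s$ depends only on $z_1$. We take both factors with values in $[0,1]$ and equal to 1 near the origin. The norms below are those of $L^2(\widetilde U)$.

For the low frequencies of $\chi u_h$ we use the identity
\[
\Lambda_h(\chi u_h)=\chi_0\Lambda_hu_h-\Lambda_h\big(\chi_0(1-\chi_1)u_h\big).
\]
By iii) and iv) of Proposition~\ref{prop:quasi}, it gives $\|\Lambda_h(\chi u_h)\|\leq2e^{-\e^2/h}$.

For the high frequencies, \eqref{eq:apriori} and the Leibniz rule give
\[
\|(1-\Lambda_h)(\chi\tilde u_h)\|\leq(2h^{m+1})^k\|\pa_{z_1}^k(\chi\tilde u_h)\|\leq C^{k+1}h^{(m+1)k}(k!)^se^{1/h}.
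\]
Take $k:=\lfloor1/h\rfloor$, so that $k!\leq h^{-k}$. The right-hand side is at most $C(Ch^{m+1-s})^ke^{1/h}$. Since $s<m+1$, this is less than $e^{-1/h}$ for small $h$. Also $\|(1-\Lambda_h)(\chi r_h)\|\leq e^{-\e^2/h}$.

Adding the three estimates, we find $\|\chi u_h\|\leq4e^{-\e^2/h}$ for small $h$. This contradicts Proposition~\ref{prop:quasi}.ii), because $\chi=1$ near the origin.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:arc} and Proposition~\ref{prop:normal}, there is a point $p\in\Omega$ near which $L$ is given by \eqref{eq:normal} and \eqref{eq:LXY}, with $m\geq2$, and with $m=2$ if $n\geq4$. Apply Theorem~\ref{thm:strong} on a cube $U\subset\Omega$. Since $m+1\geq3$, the resulting solution has the required properties.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If $n\geq4$, every nonempty open set contains a nonconstant abnormal curve by Lemma~\ref{lem:arc}.ii), so Theorem~\ref{thm:main} applies. If $n=3$, an equiregular bracket-generating distribution of rank 2 is a contact distribution, and $L$ is analytic hypoelliptic by \cite{Tre78,Tar80}.
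\end{proof}

\section{The optimal exponent in dimension three}

Derridj and Zuily \cite{DZ73} proved that, if analytic vector fields have step $k$ at a point, then near that point the solutions of $\sum_jX_j^2u=0$ are of class $G^k$. In dimension 3 our lower bound matches their upper bound.

\begin{corollary}\label{cor:sharp}
Let $n=3$, let $\g$ be an analytic abnormal arc, and let $L=X_1^2+X_2^2$. For a dense set of points $p$ of $\g$ the following holds. All solutions of $Lu=0$ defined near $p$ are of class $G^s$ near $p$ if and only if $s$ is at least the step of $\D$ at $p$.
\end{corollary}

\begin{proof}
Proposition~\ref{prop:normal} applies to every subarc of $\g$, so the points $p$ that it provides are dense. By Theorem~\ref{thm:strong} and \cite{DZ73}, it suffices to check that the step at such a point is $m+1$.

Give weight 1 to $x$ and $y$, and weight $m+1$ to $z$. By \eqref{eq:normal}, the fields $X$ and $Y$ lower the weighted order of vanishing of a function by at most 1. Hence every bracket $Z$ of length at most $m$ satisfies $(Zz)(0)=0$. On the other hand, $Z=(\operatorname{ad}X)^mY$ satisfies $(Zz)(0)=m!$.
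\end{proof}

We finish with two examples. In both, the metric on $\D$ is an arbitrary analytic one, so $L$ need not have any symmetry.

\begin{remark}
Let $\D$ be the metabelian distribution on $\R^3$ spanned by $\pa_x$ and $\pa_y+A(x,y)\pa_z$, with $A$ analytic and $\pa_xA\not\equiv0$. Its abnormal curves are the horizontal lifts of the curves in the plane variety $\{\pa_xA=0\}$ considered in \cite{LPS24}. If this variety is not discrete, then it contains an arc, and no sub-Laplacian of $\D$ is analytic hypoelliptic. The choice $A=x^2$ gives the Martinet distribution, for which the optimal exponent is 3.
\end{remark}

\begin{remark}
Let $\D$ be spanned by $\pa_x$ and $\pa_y+(x^3+xz^2)\pa_z$. The bracket of these fields is $(3x^2+z^2)\pa_z$. So $\D$ is a contact distribution outside the $y$-axis, and this axis carries all the nonconstant abnormal curves. The step along it is 4. By Theorem~\ref{thm:main}, this single curve destroys analytic hypoellipticity, and by Corollary~\ref{cor:sharp} the optimal exponent is 4 at a dense set of its points.
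\end{remark}

Rank 2 enters our proof through the normal form \eqref{eq:normal}. There is only one horizontal direction transversal to the arc, and for this reason the model $P(\eta)$ controls all the error terms. In higher rank the transversal model may involve several scales, and the estimate \eqref{eq:small} is no longer available in general.

\end{document}
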